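\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}

\renewcommand\Pr{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\PT{{\mathbf P}}
\newcommand\ET{{\mathbf E}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\TT{{\mathcal T}}
\newcommand\LL{{\mathcal L}}
\newcommand\WW{{\mathcal W}}
\newcommand\DD{{\mathcal D}}
\newcommand\cA{{\mathcal A}}
\newcommand\Car{{\mathcal C}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\ol[1]{\overline{#1}}
\newcommand\ind[1]{\mathbf 1\{#1\}}
\newcommand\diam{\operatorname{diam}}

\begin{document}
\title{Cardy's formula for Johnson--Mehl tessellations\\ and other stationary random tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Cardy's formula for critical percolation on the random Johnson--Mehl
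tessellation of the plane. In fact we prove it, almost surely in the tessellation and
up to a fixed linear change of coordinates, for every stationary ergodic tessellation
that has three cells at each vertex and satisfies a second moment condition. No
independence, correlation inequality or further symmetry is assumed of the
tessellation. We also deduce the density invariance conjecture of Benjamini and
Schramm in the Euclidean plane.
\end{abstract}

\section{Introduction and results}

Suppose that nuclei appear in the plane at random places and times, forming a Poisson
process of intensity $1$ on $\RR^2\times[0,\infty)$, and that a crystal spreads from
each at unit speed until other crystals stop it. Thus a point $x$ is claimed by the
nuclei $(w,s)$ that minimize $|x-w|+s$. The non-empty cells so obtained form the
{\em random Johnson--Mehl tessellation}, a classical model for the grains of a metal;
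see Johnson and Mehl~\cite{JM} and M{\o}ller~\cite{Moller}. If all nuclei are present
at time $0$ we obtain a random {\em Voronoi tessellation} of the plane, while
minimizing $|x-w|^2+s^2$ gives a two-dimensional {\em slice} of a three-dimensional
Voronoi tessellation.

Colour the cells independently, black with probability $p$ and white otherwise.
Bollob\'as and Riordan showed that the critical probability for the existence of an
unbounded black component is $1/2$, first for Voronoi tessellations~\cite{BRV} and
then for the other two models~\cite{BRJM}. The main question left open is what happens
at $p=1/2$. According to the conjectures of Aizenman, Langlands, Pouliot and
Saint-Aubin~\cite{LPS} and Cardy~\cite{Cardy}, the probability of crossing a large
region should have a conformally invariant limit, given by one explicit formula
whatever the tessellation.

Smirnov~\cite{Smirnov} proved this for the regular hexagonal tiling; see also
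\cite[Chapter 7]{BRbook} and~\cite{KS}. Beffara~\cite{Beffara} isolated the error term
that obstructs Smirnov's argument on other tilings. For random Voronoi tessellations,
Benjamini and Schramm~\cite{BS} proved invariance under conformal changes of the
metric, Tassion~\cite{Tassion} proved the box-crossing property, and Ahlberg,
Griffiths, Morris and Tassion~\cite{AGMT} showed that crossing probabilities hardly
depend on the realization of the tessellation. Very recently, Cardy's formula for this
model was established in a preprint of OpenAI~\cite{OAI}: for probabilities averaged
over the tessellation in all Jordan domains, and in mean square for rectangles. That
proof uses the crossing and arm estimates previously known for the Poisson--Voronoi
model.

Our aim is to prove Cardy's formula for the Johnson--Mehl model, and to show that in
fact almost nothing about the tessellation matters. From now on $p=1/2$. We write $\Pr$
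and $\E$ for probability and expectation over the colours with the tessellation fixed,
and $\PT$ and $\ET$ for those over the tessellation.

A {\em quad} $Q$ is a bounded Jordan domain $D$ with four points $x_1,\dots,x_4$ in
anticlockwise order on its boundary. Let $H(Q)$ be the event that some path in
$\ol D$, all of whose points lie in black cells, joins the arc $x_1x_2$ to the arc
$x_3x_4$. Let $\varphi$ map $D$ conformally onto an equilateral triangle of side $1$,
taking $x_1$, $x_3$ and $x_4$ to the corners, and set
\[
 \Car(Q)=|\varphi(x_2)-\varphi(x_1)|.
\]
This is Carleson's form of Cardy's formula.

\begin{theorem}\label{thJM}
For almost every realization of the random Johnson--Mehl tessellation, or of a
two-dimensional slice of the three-dimensional random Voronoi tessellation, we have
$\Pr(H(nQ))\to\Car(Q)$ as $n\to\infty$ for every quad $Q$.
\end{theorem}

Theorem~\ref{thJM} is a special case of our main result. By a {\em tessellation} we
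mean a locally finite family of closed topological discs, the {\em cells}, that cover
the plane and are the closures of the faces of a connected plane graph $\Gamma$ in
which every vertex has degree three. Cells need not be convex, and two cells may share
several edges. For a vertex $t$, let $\rho_t$ be the diameter of the union of the three
cells containing $t$.

\begin{theorem}\label{thmain}
Let $\TT$ be a random tessellation whose law is invariant and ergodic under the
translations of the plane, and suppose that
\begin{equation}\label{moment}
 \ET\sum_{t\in[0,1]^2}\rho_t^2<\infty .
\end{equation}
There is a linear map $\ell:\RR^2\to\RR^2$ with positive determinant, depending only on
the law of $\TT$, such that almost surely
\[
 \Pr(H(nQ))\to\Car(\ell Q)\qquad\hbox{as }n\to\infty
\]
for every quad $Q$. If the law of $\TT$ is invariant under a rotation through an angle
that is not a multiple of $\pi$, then $\ell$ may be taken to be the identity.
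\end{theorem}

The map $\ell$ cannot be omitted, since a linear image of a tessellation is another
tessellation. Theorem~\ref{thmain} applies, for example, to the Voronoi tessellation of
any stationary ergodic point process in general position for which \eqref{moment}
holds, however slowly its correlations decay. In the Poisson case it strengthens the
theorem of~\cite{OAI} to almost sure convergence in all Jordan domains.

Two ingredients of the proof are taken from~\cite{OAI}. One is an exact orthogonality
relation, Lemma~\ref{l_orth} below. The other is the observation that, by stationarity,
certain sums taken around long closed cluster boundaries are small; this is
\eqref{closed}. The plan of passing from closed boundaries to open ones is also
from~\cite{OAI}. In our setting no crossing estimates are available to begin with, and
we obtain them from the orthogonality relation itself. We then pass to open boundaries
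by a different construction, which closes up all the pieces of a cluster boundary at
once. Finally, having no symmetry to identify the conformal structure, we find it as
the null space of a Hermitian form.

Section~\ref{sec_basics} contains the orthogonality relation and the crossing
estimates. In Section~\ref{sec_red} we reduce Theorem~\ref{thmain} to the statement
that this Hermitian form is degenerate, Theorem~\ref{thdeg}. The proof of that
statement, in Section~\ref{sec_heart}, is the main part of the paper. In the last
section we treat nuclei of non-constant density.

\section{Basic properties}\label{sec_basics}

We identify $\RR^2$ with $\CC$, set $\tau=e^{2\pi i/3}$, and read indices modulo $3$
where appropriate. Black or white paths and circuits are made of cells, consecutive
cells sharing an edge. A {\em cluster} is a maximal connected set of cells of one
colour; we identify it with the union of its closed cells.

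Let $G$ be a finite plane graph with maximum degree at most three, and let $\Omega$ be
chosen uniformly from its subgraphs with all degrees even. Thus $\Omega$ consists of
disjoint cycles. If the faces of $G$ are coloured at random, the edges separating black
from white have this distribution. A {\em label} is a pair $\la=(L,C)$, where $L$ is a
cycle of $\Omega$ and $C$ is a component of the topological space $G\setminus L$. We
write $e\in C$ if the interior of the edge $e$ lies in $C$. A {\em tag} of $\la$ is a
vertex of $L$ whose third edge is in $C$.

When $\Omega$ comes from a colouring, the cells along $L$ on the side away from $C$
belong to one cluster $W$, and $C$ is a component of $G\setminus W$. Every such pair
$(W,C)$ arises from exactly one label, so we also write $\la=(W,C)$.

If $t$ has degree three, let $e_0(t),e_1(t),e_2(t)$ be its edges in anticlockwise
order, and set
\[
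 Z_t(\la)=\sum_k\tau^k\ind{e_k(t)\in C}.
\]
This vanishes unless $t$ is a tag of $\la$, in which case it has modulus $1$. For
functions of the configuration and a label, let
$\langle Y,Z\rangle=\E\sum_\la Y(\la)\ol{Z(\la)}$. The following lemma is proved
in~\cite[Section 2]{OAI} for the duals of simple triangulations. We repeat the argument
since we need it for other graphs.

\begin{lemma}\label{l_orth}
If $t$ and $u$ are distinct vertices of degree three, then
$\langle Z_t,Z_u\rangle=0$ and $\langle Z_t,Z_t\rangle=\Pr(t\in\Omega)$.
\end{lemma}

\begin{proof}
A vertex of $\Omega$ is a tag of exactly one label, which gives the second statement.
For the first we may assume that $G$ is connected. Subdivide $e_j(t)$ at a point $x_j$
close to $t$, and $e_k(u)$ at a point $y_k$ close to $u$. Consider the subgraphs with
odd degree at $x_j$ and $y_k$ only. They are as numerous as the even subgraphs, and each
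consists of an $x_j$--$y_k$ path and some cycles. A given cycle $L$ can occur in one of
them only if $x_j$ and $y_k$ lie in the same component of $G\setminus L$. In that case,
adding a fixed path in this component modulo $2$ shows that $L$ occurs in them exactly
as often as in even subgraphs. Hence the expected number of labels with
$e_j(t),e_k(u)\in C$ is the mean number of cycles in these subgraphs.

Each of them arises from a unique subgraph $O$ with odd degree at $t$ and $u$ only, by
adding the short edges $tx_j$ and $uy_k$ modulo $2$. Fix $O$, and let $c(j,k)$ be the
resulting number of cycles. It suffices to show that $\sum_{j,k}\tau^{j-k}c(j,k)=0$.
If $t$ or $u$ has degree one in $O$, then $c$ does not depend on the corresponding
index. Suppose that both have degree three. If just one path of $O$ joins $t$ to $u$,
then $c(j,k)$ is a constant plus $\ind{j=j_0}+\ind{k=k_0}$ for some $j_0,k_0$, and the
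sum vanishes. Otherwise three paths join $t$ to $u$, and by planarity their cyclic
orders at the two ends are opposite. Then $c(j,k)$ is a constant plus $\ind{j+k=k_0}$,
and the sum is $\tau^{-k_0}\sum_j\tau^{2j}=0$.
\end{proof}

Now consider a tessellation, and let $z(V)$ be the centroid of the cell $V$. Direct
$e_k(t)$ away from $t$, let $V$ and $V'$ be the cells on its left and right, and set
$d_k(t)=z(V)-z(V')$. Note that $\sum_kd_k(t)=0$ and $|d_k(t)|\le\rho_t$. The real-linear
maps $\CC\to\CC$ form a two-dimensional complex vector space $\LL$, in which we take
$z\mapsto z$ and $z\mapsto\ol z$ as an orthonormal basis. For $\ell\in\LL$ write
$\ol\ell$ for the map $z\mapsto\ol{\ell(z)}$, and set
$a^\ell(t)=\frac13\sum_k\tau^{-k}\ell(d_k(t))$. Then
\begin{equation}\label{split}
 \ell(d_k(t))=\tau^ka^\ell(t)+\ol{\tau^ka^{\ol\ell}(t)} .
\end{equation}
For a set $C$ of edges and $U\subset\RR^2$, let
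\[
 X^\ell(C;U)=\sum_{t\in U}a^\ell(t)\sum_k\tau^k\ind{e_k(t)\in C}.
\]
This is linear in $\ell$, additive in $C$ and in $U$, and independent of which edge at
$t$ is numbered $0$. For a label $\la=(W,C)$ we write $X^\ell_\la(U)=X^\ell(C;U)$ and
$X^\ell_\la=X^\ell_\la(\RR^2)$. We define $X^\ell_\la(g)$ for a real function $g$ by
giving the term of $t$ the weight $g(t)$. In any finite plane graph of maximum degree
three that contains the cells meeting $U$, Lemma~\ref{l_orth} gives
\begin{equation}\label{bessel}
 \E\sum_\la|X^\ell_\la(U)|^2=\frac34\sum_{t\in U}|a^\ell(t)|^2 ,
\end{equation}
and similarly with weights.

For the rest of this section we consider a sequence $\TT_n$ of tessellations with the
following property. Here {\em squares} are half-open and axis-parallel, with rational
corners, and $|U|$ denotes area.
\begin{itemize}
\item[(H1)] There is a constant $\kappa$ such that, for every square $U$, the largest
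diameter of a cell meeting $U$ tends to $0$, and
$\limsup_{n}\sum_{t\in U}\rho_t^2\le\kappa|U|$.
\end{itemize}
We suppress $n$ in the notation. All regions are fixed before $n\to\infty$, and all
estimates are asserted only for sufficiently large $n$. Unless we say otherwise,
constants, including the positive constants $c$, depend only on $\kappa$.

Let $D$ be a polygon with boundary points $y_0,y_1,y_2$ in anticlockwise order. The
cells meeting $\ol D$, together with any they enclose, form a disc $D_n$ whose boundary
cycle follows $\partial D$ to within $o(1)$. Move each $y_j$ by $o(1)$ to an interior
point of an edge of this cycle, and let $A_j$ be the arc from $y_{j+1}$ to $y_{j+2}$.
Form a graph $G(D)$ from the part of $\Gamma$ in $D_n$ by adding a vertex $u$ outside
$D_n$ and an edge $f_j$ from $u$ to each $y_j$. There are three new faces, one along
each $A_j$.

Colour the new face along $A_j$ white, the other two black, and the cells of $D_n$ at
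random. Let $W_j$ be the cluster of the white new face, and $C_j$ the component of
$G(D)\setminus W_j$ containing $f_j$. Set
\[
 h_j(e)=\Pr(e\in C_j),\qquad F(e)=\sum_j\tau^jh_j(e).
\]
This is a version of Smirnov's observable. The edges $f_0,f_1,f_2$ are in clockwise
order at $u$. So, when all faces of $G(D)$ are coloured at random, the inner product of
the function $\ind{e\in C}$ with $Z_u$ is $F(e)/4$. By Lemma~\ref{l_orth}, at every
vertex $t\ne u$ of degree three we have $\sum_k\tau^kF(e_k(t))=0$, so
$F(e_k(t))=\alpha_t+\gamma_t\tau^k$ for some $\alpha_t,\gamma_t$. The functions
$\ol{Z_t}$ are orthogonal and $\langle\ol{Z_t},Z_u\rangle=3\gamma_t/4$, so Bessel's
inequality gives
\begin{equation}\label{energy}
 \sum_t|\gamma_t|^2\le2 .
\end{equation}

For an edge $e$ of $A_0$ we have $h_0(e)=0$. Also, $e\notin C_1$ exactly when $W_1$
meets the part of $A_0$ from $y_1$ to $e$, and similarly for $C_2$. Thus, with paths
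taken in $D_n$ and $e$ included in both subarcs,
\begin{equation}\label{bdry}
\begin{aligned}
 1-h_1(e)&=\Pr(\hbox{a white path joins $A_1$ to the subarc $[y_1,e]$ of $A_0$}),\\
 1-h_2(e)&=\Pr(\hbox{a white path joins $A_2$ to the subarc $[e,y_2]$ of $A_0$}).
\end{aligned}
\end{equation}
The same holds with the indices permuted cyclically.

\begin{lemma}\label{l_RSW}
Every rectangle, in any position, is crossed the long way by a white path with
probability at least $c>0$, where $c$ depends only on $\kappa$ and the aspect ratio.
\end{lemma}

\begin{proof}
Let $K$ be a large constant. Since (H1) is unaffected by a change of unit, it suffices
to consider $D=[0,L]\times[0,K]$ in suitable coordinates, with $L$ arbitrary. For an
integer $x$ with $K\le x\le L-K$, place $y_0,y_1,y_2$ on the bottom side at $x-K/2$,
$x$ and $x+K/2$.

For $2\le s\le K/4$, follow the semicircle of radius $s$ about $y_1$, continuing both
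ends straight down until they leave $D_n$. The edges of the cells visited contain a path
from an edge $e_s'$ of $A_2$ to an edge $e_s$ of $A_0$. As $h_0(e_s)=h_2(e_s')=0$,
\[
 \tfrac{\sqrt3}{2}\bigl(h_2(e_s)+h_0(e_s')\bigr)
 =\operatorname{Im}\bigl(\tau^{-1}(F(e_s)-F(e_s'))\bigr)\le\sqrt3\sum|\gamma_t| ,
\]
where the sum is over the vertices of these cells. A vertex $t$ appears for a set of $s$
of measure $O(\rho_t)$, and only if $s=|t-y_1|+o(1)$. Integrate with respect to $ds/s$.
By the Cauchy--Schwarz inequality, \eqref{energy} and (H1),
\[
 \log(K/8)\min_sh_2(e_s)
 =O\Bigl(\sum_{1\le|t-y_1|\le K}\frac{|\gamma_t|\rho_t}{|t-y_1|}\Bigr)
 =O\bigl(\sqrt{\log K}\bigr).
\]
So if $K$ is large enough, then $h_2(e_s)\le1/2$ for some $s$. By \eqref{bdry}, with
probability at least $1/2$ a white path in $D_n$ joins two points of the bottom side that
enclose the interval $[x+1/4,x+3/2]$.

By Harris's lemma, this happens for every $x$ with probability at least $2^{-L}$. From
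the intervals spanned by these paths, choose a minimal family covering $[K+1,L-K]$.
Consecutive intervals in the family interlace, so the corresponding paths meet. (This
way of chaining paths is used in~\cite{KST}, for example.) We obtain a white path in
$D_n$ running from $K+1$ to $L-K$ horizontally, and the lemma follows.
\end{proof}

We shall use three standard consequences of Lemma~\ref{l_RSW}, for either colour; see
\cite{BRbook}. An annulus of given shape contains a monochromatic circuit surrounding its
centre with probability bounded below. A monochromatic path crosses a round annulus with
radii $a<b$ with probability $O((a/b)^c)$. And, by the van den Berg--Kesten
inequality~\cite{BK}, if an annulus is crossed by a white path with probability $q$, then
it is crossed by $j$ disjoint white paths with probability at most $q^j$.

\begin{lemma}\label{l_cont}
If two edges of $D_n$ are within distance $s$, then their values of $h_j$ differ by
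$O(s^c)+o(1)$. The constant depends on the marked polygon, and may be taken to be the same
for similar marked polygons of comparable size. Also, $h_{j+1}+h_{j+2}=1+o(1)$ on $A_j$.
\end{lemma}

\begin{proof}
We may assume that $s$ is small. The two edges are joined by a path of $G(D)$ within
distance $O(s)$ of some point $x$. Suppose first that $x$ is at distance at least
$\sqrt s$ from $A_j$. Then a black circuit about $x$, between radii $O(s)$ and
$\sqrt s/2$, keeps $W_j$ away from this path, so both edges or neither are in $C_j$.
Otherwise, a white circuit about $x$, between radius $2\sqrt s$ and a small constant
radius, contains a crosscut of $D_n$ that starts on $A_j$ and separates both edges from
$y_j$. Then neither is in $C_j$. In each case the circuit exists with probability
$1-O(s^c)$.

The second event in \eqref{bdry} fails exactly when a black path joins $A_1$ to the
subarc $[y_1,e)$. So $1-h_1(e)-h_2(e)$ is non-negative, and is at most the probability
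that the cell at $e$ is joined to $A_1$ by a white path. This is $o(1)$ away from $y_2$,
and the first part deals with a neighbourhood of $y_2$.
\end{proof}

\section{Reduction to the degeneracy of a Hermitian form}\label{sec_red}

We first show that Cardy's formula holds whenever, for one linear map, almost all of the
sum \eqref{bessel} comes from clusters contained in $U$. This is a local condition on the
tessellation. The labels of such clusters, and their tags, are the same in every graph
$G(D)$ with $\ol U\subset D$.

\begin{lemma}\label{l_crit}
Suppose that $\TT_n$ satisfies {\rm(H1)}, and that the following holds for some non-zero
$\ell\in\LL$.
\begin{itemize}
\item[{\rm(H2)}] For every square $U$,
\[
 \frac34\sum_{t\in U}|a^{\ol\ell}(t)|^2-\E\sum_{\la=(W,C):\ W\subset U}|X_\la^{\ol\ell}|^2\to0 .
\]
\end{itemize}
Then $\ell$ has positive determinant, and $\Pr(H(Q))\to\Car(\ell Q)$ for every quad $Q$.
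\end{lemma}

\begin{proof}
Let $D$ be a polygon with three marked points. By Lemma~\ref{l_cont}, every subsequence
has a further subsequence along which the $h_j$ converge uniformly to continuous
functions on $\ol D$. Let $F_\infty$ be the corresponding limit of $F$. It maps $y_j$ to
$\tau^j$, and $A_j$ into the segment joining $\tau^{j+1}$ to $\tau^{j+2}$.

Let $U$ be a square with $\ol U\subset D$. By \eqref{bessel}, the expression in (H2) is
the contribution to $\E\sum_\la|X^{\ol\ell}_\la(U)|^2$, in $G(D)$, of the labels with
$W\not\subset U$. Since $Z_u$ is supported on such labels,
$\langle\ol{X^{\ol\ell}(U)},Z_u\rangle\to0$. Now let $g$ be a smooth real function with
compact support in $D$. Approximating $g$ uniformly by step functions, and bounding the
error by \eqref{bessel} and (H1), we see that
$\langle\ol{X^{\ol\ell}(g)},Z_u\rangle\to0$. On the other hand
$\langle X^\ell(g),Z_u\rangle=0$ by Lemma~\ref{l_orth}. Adding, and using
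\eqref{split},
\begin{equation}\label{weak}
 \sum_tg(t)\sum_k\ell(d_k(t))F(e_k(t))\to0 .
\end{equation}

Group this sum by edges. An edge $e=e_k(t)$ with other end $t'$ contributes
$(g(t)-g(t'))\,\ell(d_k(t))F(e)$, and the coefficient of $F(e)$ here is $O(\rho_t^2)$.
Let $\psi$ be a smooth function close to $F_\infty$. With a total error of
$O(\sup|F_\infty-\psi|)+o(1)$, we may replace $\ell(d_k(t))F(e)$ by the integral of
$\psi\,d\ell$ along the segment joining the two centroids. The sum then becomes
$\sum_tg(t)\int_{\Delta_t}d\psi\wedge d\ell$, where $\Delta_t$ is the oriented triangle
spanned by the centroids of the cells at $t$. These triangles are the images of the faces
of the dual graph under a map that moves points by $o(1)$. So, counted with signs, they
cover almost every point once, and the sum tends to
$\int g\,d\psi\wedge d\ell=-\int\psi\,dg\wedge d\ell$. Thus \eqref{weak} gives
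\begin{equation}\label{CR}
 \int F_\infty\,dg\wedge d\ell=0\qquad\hbox{for every }g .
\end{equation}

On $\partial D$, the function $F_\infty$ winds once anticlockwise around each point
inside the triangle with corners $\tau^j$, and around no point outside it. If $\ell$ were
singular then, taking $D$ convex, \eqref{CR} would make $F_\infty$ constant on a family
of parallel chords. It would then omit the value $0$, which is impossible. So $\ell$ is
invertible, and by \eqref{CR} and Weyl's lemma $F_\infty\circ\ell^{-1}$ is holomorphic.
The argument principle shows that $\ell$ preserves orientation, and that
$F_\infty\circ\ell^{-1}$ is the conformal map from $\ell D$ onto the triangle with the
prescribed corners. In particular, the limit does not depend on the subsequence. By
\eqref{bdry}, for a polygonal quad $Q$ the probability of a crossing in $D_n$ tends to
$\Car(\ell Q)$.

For a general quad $Q$, take a homeomorphism of the plane mapping the unit square, with
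its corners, to $Q$. Approximate the image of $[-s,1+s]\times[s,1-s]$ by a polygonal quad
$Q_s$, so closely that for large $n$ a black crossing of $Q_s$ implies $H(Q)$. As $s\to0$
the boundaries converge uniformly, so $\Car(\ell Q_s)\to\Car(\ell Q)$ by Rad\'o's theorem
\cite[Theorem 2.11]{Pom}. Hence $\liminf\Pr(H(Q))\ge\Car(\ell Q)$. The same argument for
white crossings in the other direction, which rule out $H(Q)$, gives the upper bound.
\end{proof}

Now let $\TT$ be as in Theorem~\ref{thmain}, and set $\TT_n=n^{-1}\TT$. We use the
ergodic theorem~\cite{NZ} in the following form. Let $\nu$ be a measure on the plane,
determined by $\TT$ in a way that commutes with translations, and having finite intensity
$\ol\nu$. Then almost surely $n^{-2}\nu(nU)\to\ol\nu\,|U|$ for every polygon $U$.

Apply this to $\sum_t\rho_t^2\ind{\rho_t\ge R}\delta_t$ for $R=0,1,2,\dots$. It follows
that $\rho_t=o(|t|)$ as $|t|\to\infty$, and that (H1) holds almost surely with a
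deterministic $\kappa$. By Lemma~\ref{l_RSW}, almost surely all clusters of $\TT$ are
finite. Hence Lemma~\ref{l_orth} and \eqref{bessel} hold for $\Gamma$ itself: apply them
to the part of $\Gamma$ inside a large cycle, and note that the labels with a tag in a
given bounded set eventually stabilize.

Let $t(\la)$ be the lexicographically first tag of $\la$. Define $\mu(\ell)$ and
$\mu_R(\ell)$, for $0<R\le\infty$, to be the intensities of the measures
\[
 \frac34\sum_t|a^\ell(t)|^2\delta_t\qquad\hbox{and}\qquad
 \E\sum_{\la=(W,C):\ \diam W\le R}|X^\ell_\la|^2\,\delta_{t(\la)} .
\]
Applying \eqref{bessel} to a large square shows that $\mu_R\le\mu$ for finite $R$, and
$\mu_R$ increases to $\mu_\infty$ as $R\to\infty$. Thus
\[
 M(\ell)=\mu(\ell)-\mu_\infty(\ell)
\]
is a positive semi-definite Hermitian form on $\LL$.

Since $\mu_\infty-\mu_R\to0$, the ergodic theorem also gives the following, almost
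surely. For every bounded set $U$ and every $\delta>0$, in $\TT_n$ we have
\begin{equation}\label{closed}
 \E\sum|X^\ell_\la|^2\to0 ,
\end{equation}
where the sum is over the labels $(W,C)$ with $\diam W\ge\delta$ and all tags in $U$.

\begin{theorem}\label{thdeg}
Under the assumptions of Theorem~\ref{thmain}, the form $M$ vanishes at some non-zero
element of $\LL$.
\end{theorem}

We prove this in the next section. Let us first deduce the main results.

\begin{proof}[Proof of Theorem~\ref{thmain}]
Choose $\ell\ne0$ with $M(\ol\ell)=0$. The expression in (H2) is non-negative. Its first
term tends to $\mu(\ol\ell)|U|$, and the lower limit of its second is at least
$\mu_R(\ol\ell)|U|$ for every finite $R$. So (H2) holds almost surely, and
Lemma~\ref{l_crit} gives the convergence.

That lemma also shows that the null space of $M$ contains no non-zero singular map, so it
is one-dimensional. Suppose that the law of $\TT$ is invariant under rotation through an
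angle $\theta\notin\pi\mathbb Z$. Composition with this rotation preserves $M$, and has
the eigenvectors $z$ and $\ol z$, with distinct eigenvalues. So $\ell$ is a multiple of
one of them. As it preserves orientation, it is a multiple of $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thJM}]
In both models, almost surely the cells are discs and meet three at a vertex; see
\cite{Moller} and \cite[Section 2]{BRJM}. Both are invariant under all isometries, and are
ergodic as factors of a Poisson process. Except with probability $O(e^{-cR^2})$, the cells
meeting the unit square have diameter at most $R$ and are determined by the nuclei within
distance $R$ of it. Any three nuclei give rise to at most two vertices. Hence
\eqref{moment} holds, and Theorem~\ref{thmain} applies.
\end{proof}

\section{Closing up long boundaries}\label{sec_heart}

The idea of the proof of Theorem~\ref{thdeg} is as follows. The value $M(\ell)$ measures
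the sums $X^\ell_\la(S)$ for long boundaries that enter and leave a triangle $S$. We
surround $S$ by a white wall, shielded from the inside by a black barrier. This joins the
pieces of such a boundary into closed ones, whose sums are negligible by \eqref{closed}.
So $X^\ell_\la(S)$ is minus a sum taken along the wall. At a suitable scale the latter is
proportional to length on each side of $S$, and so is described by three numbers. These
satisfy two independent linear relations. As $\LL$ has dimension two, some $\ell$ makes
all three small.

Throughout, we work with $\TT_n$ for a realization of $\TT$ for which the almost sure
statements of the last section hold. We write $X$, without a superscript, for the vector
$(X^z,X^{\ol z})\in\CC^2$, and $B(x,b)$ for the open disc with centre $x$ and radius $b$.
We begin with three estimates.

\begin{lemma}\label{l_count}
Given $x$ and $b$, there is a random variable $N$ with $\E N^3=O(1)$, determined by the
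colours of the cells meeting $B(x,2b)$, with the following property. Let $G$ be a subgraph
of $\Gamma$ containing the boundaries of these cells. Let $W$ be a union of white cells,
each joined within $W$ to the outside of $B(x,2b)$. Then at most $N$ components of
$G\setminus W$ meet $B(x,b)$ and have diameter at least $b/100$.
\end{lemma}

\begin{proof}
Set $s=b/1000$. Each such component contains a path crossing one of $O(1)$ fixed annuli
with radii $s$ and $4s$. Suppose that $j\ge2$ paths from different components cross the
same annulus, cutting it into $j$ sectors.

Each sector contains an arc of the middle circle joining its two sides. If the cells
meeting this arc all avoided $W$, their boundaries would connect two of the components. So
some cell of $W$ lies in the sector and within $o(1)$ of the middle circle. A white path in
$W$ leads from this cell to the boundary of the annulus, and it cannot leave the sector. We
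obtain $j$ disjoint white paths, each crossing the annulus with radii $3s/2$ and $2s$ or
that with radii $3s$ and $7s/2$. The maximum number of such paths has a geometric tail.
\end{proof}

The next lemma bounds the contribution of a small region by a local random variable. The
exploration used in its proof is of the kind used by Garban, Pete and
Schramm~\cite{GPS}.

\begin{lemma}\label{l_local}
There is a constant $K$ with the following property. For every polygon
$U\subset B(x,b)$ there is a function $\xi_U$ of the colours of the cells meeting
$B(x,Kb)$ such that $\E\xi_U^{3/2}=O(b^{3/2})$ and, in every colouring of $\Gamma$, every
white cluster $W$ that leaves $B(x,Kb)$ satisfies
\[
 \sum_C|X(C;U)|\le\xi_U .
\]
Here the sum is over the components $C$ of $\Gamma\setminus W$ with diameter at least
$b/100$.
\end{lemma}

\begin{proof}
Reveal the colours of the cells meeting the circle $\partial B(x,Kb)$; call these cells the
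{\em ring}. At each stage, let $\DD$ be the component of unrevealed cells containing
$B(x,3b)$. It is a disc, and the colours of the cells just outside it divide its boundary
into black and white arcs. If two arcs meet at a vertex whose third cell does not meet
$B(x,3b)$, reveal that cell. Continue until there is no such vertex. Given the outcome, the
cells of $\DD$ are coloured uniformly at random.

Let $k$ be the final number of white arcs. By induction, every revealed cell is joined to
the ring by a path of revealed cells of its own colour. If $k\ge2$, then each white arc ends
within $o(1)$ of $B(x,3b)$. The white paths from these ends are disjoint until they reach
the ring, since otherwise they would cut off a black arc from the ring. So, for $K$ large,
$\Pr(k\ge j)\le10^{-j}$ for all $j\ge2$.

Let $G$ be the part of $\Gamma$ in the closed disc $\DD$. For a non-empty set $\cA$ of white
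arcs, let $W_\cA$ consist of the outside cells along these arcs and the cells of $\DD$ joined
to them by white paths in $\DD$. Define
\[
 \xi_U=\sum_\cA\sum_{C}|X(C;U)| ,
\]
where $C$ runs over the components of $G\setminus W_\cA$ with diameter at least $b/100$.

Given $W$, let $\cA$ be the set of white arcs whose cells belong to $W$. If $\cA$ is empty,
then $W$ avoids $\DD$ and every $X(C;U)$ is zero. Otherwise
$G\setminus W=G\setminus W_\cA$, so each component $C$ of $\Gamma\setminus W$ meets $G$ in a
union of components of $G\setminus W_\cA$. Each of these is either all of $C$ or reaches
$\partial\DD$. The stated inequality follows.

To bound the moment, fix the exploration and $\cA$. Add to $G$ one edge outside $\DD$ across
each gap between consecutive arcs of $\cA$. Colour all faces of the new graph at random. With
probability at least $2^{-k-1}$, the outer face is white and the faces over the gaps are black.
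In this case the components of $G\setminus W_\cA$ are exactly those in the labels of the outer
cluster. So \eqref{bessel} gives $\E\sum_C|X(C;U)|^2=O(2^kb^2)$. At most $N$ components
contribute to $\xi_U$, where $N$ is as in Lemma~\ref{l_count}. By the inequalities of
Cauchy--Schwarz and H\"older, the $3/2$ power of the term of $\cA$ has mean at most
$(\E N^3)^{1/4}\,O(2^kb^2)^{3/4}$. There are fewer than $2^k$ sets $\cA$. Hence the conditional
mean of $\xi_U^{3/2}$ is $O(5^kb^{3/2})$, and $\E5^k=O(1)$.
\end{proof}

\begin{lemma}\label{l_arm}
If $U\subset B(x,b)$ and $b\le\delta/10$, then
\[
 \E\sum_{\la=(L,C):\ \diam L\ge\delta}|X_\la(U)|^2=O\bigl(b^2(b/\delta)^c\bigr).
\]
\end{lemma}

\begin{proof}
By a limiting argument, we may replace $\Gamma$ by its part inside a large cycle. Consider the
paths $P$ in $\Gamma$ that have their first vertex in $B(x,2b)$, their last vertex outside
$B(x,\delta/3)$, and all other vertices in the annulus between. Every cycle that contributes to
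the sum contains such a path.

Fix $P$ with $\Pr(P\subset\Omega)>0$. Let $\Gamma_P$ be obtained by deleting the third edge at
each interior vertex of $P$. A uniformly random even subgraph of $\Gamma_P$ contains $P$ with
probability $1/2$. Given that it does, it is distributed as $\Omega$ given $P\subset\Omega$. If
$L\supset P$, then the deleted edges are dead ends in $\Gamma\setminus L$, so deleting them does
not affect the sums $X_\la(U)$. By Lemma~\ref{l_orth} applied to $\Gamma_P$,
\[
 \E\sum_{\la:\ L\supset P}|X_\la(U)|^2=O(b^2)\,\Pr(P\subset\Omega).
\]
The number of paths $P$ contained in $\Omega$ is at most twice the number of disjoint white
crossings of a slightly narrower annulus. Its mean is therefore $O((b/\delta)^c)$. Summing over
$P$ gives the result.
\end{proof}

\medskip
We now construct the wall and the barrier. For an equilateral triangle $\Delta$, let $\Delta_h$
be the triangle obtained by moving each side outwards a distance $h$. Suppose that the side
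length of $\Delta$ is a multiple of $\eps$, and cut $\partial\Delta$ into segments of length
$\eps$. Divide the {\em tube} $\Delta_{7\eps}\setminus\Delta$ into {\em blocks}: the rectangles
standing on these segments, and three corner pieces. We define $\xi_U$ for a block $U$ using
$b=20\eps$.

Place a point of $\partial\Delta_{2\eps}$ opposite each end of a segment, and a few more near the
corners, so that consecutive points are between $\eps/2$ and $\eps$ apart. About each, draw the
annulus with radii $\eps$ and $6\eps/5$. These are the {\em inner annuli}. Define the {\em outer
annuli} in the same way using $\partial\Delta_{5\eps}$. Circuits in consecutive annuli must meet.
So black circuits in all the inner annuli form a connected {\em barrier}, which surrounds
$\Delta_{\eps/2}$ and lies in $\Delta_{7\eps/2}$. White circuits in all the outer annuli form a
{\em wall}, which lies in the tube and surrounds $\Delta_{7\eps/2}$.

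A {\em channel} around $\Delta$ is a random colouring conditioned to contain a barrier and a wall.
Given a channel, let $W^*$ be the white cluster containing the wall, and $C^*$ the component of
$\Gamma\setminus W^*$ that meets $\Delta$. For each block $U$, set
\[
 Y_U=X(C^*;U).
\]

Call a measure on the colourings of a bounded region {\em bounded} if it is at most $\Lambda$ times
the uniform measure, with $\Lambda$ independent of $n$. Call it {\em locally bounded} if its marginal
on the cells meeting any disc of radius $O(\eps)$ is at most a constant times the uniform measure,
where the constant is also independent of $\eps$ and of the triangles involved.

A channel is bounded, by Lemma~\ref{l_RSW} and Harris's lemma; note that no cell meets both an inner
and an outer annulus. It is also locally bounded. Indeed, only $O(1)$ annuli come near a given disc,
and omitting the conditions on these increases the probability of the conditioning event by at most a
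constant factor. In particular, Lemma~\ref{l_local} gives
\begin{equation}\label{Ymoment}
 \E|Y_U|^{3/2}=O(\eps^{3/2}).
\end{equation}

We shall also need to {\em repair} an annulus that may lack its circuit. By Harris's lemma and
Strassen's theorem~\cite{Strassen}, there is a random map on the colourings of the cells meeting the
annulus with two properties: it changes cells only to the required colour, and it takes the uniform
measure to the uniform measure conditioned on the existence of the circuit. Such a map multiplies the
constant $\Lambda$ by $O(1)$. When several annuli are repaired, we do this in $O(1)$ rounds, the annuli
in each round having no cells in common. Then the final colours in a disc of radius $O(\eps)$ depend
only on $O(1)$ repairs and on the initial colours in a disc of radius $O(\eps)$. Hence repairs preserve
both kinds of boundedness. This remains true if the set of annuli repaired is random, as we may sum
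over the possibilities for this set, or for its part near the disc.

\medskip
Let $S$ be an equilateral triangle of side $1$, with sides $s_0,s_1,s_2$. Let $\delta>0$ be small, and
let $r=2^{-J}$ and $\eps=2^{-k}r$. For each $i$, let $\Delta^i\supset S$ be a larger equilateral triangle
one of whose sides contains $s_i$ as a union of segments. Let $\zeta_0,\zeta_1,\zeta_2$ be independent
channels around these triangles. Cut $\partial S$ into {\em intervals} of length $r$. For an interval
$I\subset s_i$, let $Y_I$ be the sum of $Y_U$ over the blocks standing on $I$, computed in $\zeta_i$.

Let $G$ be either $\Gamma$ or the graph $G(S_{2\delta})$, with the corners marked so that $A_i$ is next to
$s_i$. Let $\omega$ be a uniformly random colouring of $G$, independent of the channels. Let $\WW$ consist
of the empty set and the white clusters of $\omega$ that meet $S_{\delta/2}$ and leave $S_\delta$. Then
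$|\WW|\le1+N_\delta$, where $N_\delta$ is the maximum number of disjoint white paths crossing from
$S_{0.6\delta}$ to $\partial S_{0.9\delta}$. Note that $N_\delta$ has a geometric tail, and is independent
of the colours of the cells meeting $S_{\delta/4}$.

Given $W\in\WW$, call an interval {\em clear} if its distance from $W$, and from the corners of $S$, is
more than $3r$. The edges within distance $2r$ of a clear interval $I$ all lie in one component $C$ of
$G\setminus W$; we then write $I\subset C$. This notation is used only for clear intervals.

\begin{lemma}\label{l_transport}
Given $\delta,\eta>0$, if $J$ and $k$ are at least some constant depending on $\delta$ and $\eta$, then
for any choice of the $\Delta^i$ and all sufficiently large $n$,
\[
 \E\sum_{W\in\WW}\ \sum_C\Bigl|X(C;S)+\sum_{I\subset C}Y_I\Bigr|\le\eta ,
\]
where $C$ runs over the components of $G\setminus W$ that leave $S_\delta$.
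\end{lemma}

\begin{proof}
In this proof constants may depend on $\delta$. First we combine the channels into one colouring $\zeta$
of the cells meeting the tube around $S$. Along $s_i$, at distance at least $r/2$ from the corners, copy
$\zeta_i$. Colour the remaining cells at random, and then repair the inner annuli within distance $r$ of
the corners. Thus $\zeta$ contains a barrier, and its law is bounded and locally bounded.

For each $W\in\WW$ we construct a colouring $\omega'$ of the cells meeting $S_{\delta/4}$. Start from
$\omega$. Give each cell meeting the tube its colour in $\zeta$, unless it belongs to $W$ or is adjacent to
$W$. Then repair the outer annuli within distance $r$ of $W$ or of a corner. Every other outer annulus
already contains a white circuit, so $\omega'$ contains a wall. Extend $\omega'$ to $\Gamma$ using
independent random colours.

Consider the measure obtained by summing the law of $\omega'$ over $W\in\WW$. We claim that it is bounded
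and locally bounded. Indeed, given that a particular set $W$ belongs to $\WW$, the cells neither in $W$ nor
adjacent to it are uniformly coloured. So copying $\zeta$ multiplies any marginal by at most the
corresponding constant for $\zeta$. Summing over $W$ costs a factor of at most $1+\E N_\delta$, by the
independence noted above. Finally, repairs preserve the bounds.

Let $W'$ be the white cluster of $\omega'$ containing the wall. Every cell of $W$ is still white. As $W$ is
empty or leaves $S_\delta$, every cell of $W$ inside the wall belongs to $W'$. Conversely, every cell of
$W'$ inside the barrier of $\zeta$ belongs to $W$. To see this, follow a white path from the wall to such a
cell, and consider the last cell of the barrier that it visits. This cell is black in $\zeta$ but white in
$\omega'$, so it is in $W$. After that the path cannot leave $W$, since the neighbours of $W$ in
$S_{7\eps/2}$ are still black. In particular, $W$ and $W'$ agree on $S_{\eps/2}$.

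Call a component of $\Gamma\setminus W'$ a {\em hole} if it contains an edge with an end in $S$. A hole lies
inside the wall, so it is contained in one component of $G\setminus W$. For $C$ as in the statement, let $C'$
be the union of the holes contained in $C$. Then $X(C';S)=X(C;S)$, so
\begin{equation}\label{decomp}
 X(C;S)=X(C';\RR^2)-\sum_UX(C';U),
\end{equation}
where the sum is over the blocks. Since $C$ leaves $S_\delta$, each hole in $C'$ reaches
$\partial S_{\eps/2}$, and so has diameter at least $\eps/3$. By Lemma~\ref{l_count}, applied near each block,
the number of these holes has mean bounded independently of $n$. Each hole forms a label with $W'$. As the
measure is bounded, \eqref{closed} and the Cauchy--Schwarz inequality give
\begin{equation}\label{holes}
 \E\sum_{W}\sum_C|X(C';\RR^2)|\to0 .
\end{equation}

It remains to compare the blocks in \eqref{decomp} with those of the channels. Call an interval
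$I\subset s_i$ {\em good} if the following holds in $\zeta_i$, whichever circuits are chosen for the wall:
every white path of diameter at least $r/10$ lying in the tube within distance $r$ of $I$ contains a cell of
the wall.

If $I$ is not good, then the wall and a long white path in the tube occur disjointly. In an unconditioned
colouring, such a path exists with probability $O(e^{-cr/\eps})$, since it is blocked by a black crossing of
the tube at any one of $cr/\eps$ independent places. Conditioning on the barrier can only make the disjoint
occurrence less likely, and does not change the probability of the wall. So the van den Berg--Kesten
inequality gives
\begin{equation}\label{good}
 \Pr(I\hbox{ is not good})=O(e^{-cr/\eps}).
\end{equation}

\begin{claim*}
If $I$ is good and $I\subset C$, then $X(C';U)=Y_U$ for every block $U$ on $I$.
\end{claim*}

Let $e$ be an edge with an end in such a block. Then $e\in C'$ exactly when $e$ is joined to $S$ in
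$\Gamma\setminus W'$, and $e\in C^*$ exactly when $e$ is joined to $\Delta^i$ in $\Gamma\setminus W^*$. Within
distance $r$ of $I$ the tube has the same colours in $\omega'$ and $\zeta_i$, and we may use the same circuits
for the two walls. We shall show that the first condition depends only on this part of the tube. The same
argument applies to the second, so the claim follows.

Within distance $r$ of $I$, no cell of $W'$ lies inside the barrier. Since $I$ is good, a cell inside the wall
and within distance $2r/3$ of $I$ belongs to $W'$ if and only if a white path of diameter less than $r/10$ in
the tube joins it to the wall. So it is enough to show that if $e$ is joined to $S$ in $\Gamma\setminus W'$,
then it is joined to $S$ by such a path within distance $r/2+o(1)$ of $I$.

Suppose that a given path gets to distance $r/2$ from $I$ before reaching $S$. Up to that time, it contains a
path $P$ that runs between $S$ and the wall from one end to the other of a stretch of tube of length $r/3$. At
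the middle of the stretch, take the segment perpendicular to $s_i$ from $S$ up to, but not including, its first
point on $P$. Suppose that a cell meeting this segment met $W'$. Then, as $P$ avoids $W'$, some cell of $W'$
near the segment would lie on the same side of $P$ as $S$. Any white path from this cell to the wall would have
to pass round an end of $P$, and so have diameter more than $r/10$, a contradiction. Hence the boundaries of the
cells meeting the segment avoid $W'$. They link $P$ to $S$, proving the claim.

\smallskip
If $I$ is clear but $I\not\subset C$, then $X(C';U)=0$ for the blocks on $I$. Call a block {\em bad} if it is a
corner piece, or stands on an interval that is not both clear and good. By \eqref{decomp}, the claim and
Lemma~\ref{l_local}, the sum over $C$ in the statement is at most
\[
 \sum_C|X(C';\RR^2)|+\sum_{U\ \mathrm{bad}}\xi_U(\omega')+\sum_{I\ \mathrm{not\ good}}|Y_I| .
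\]
By local boundedness, $\E\sum_W\xi_U(\omega')^{3/2}=O(\eps^{3/2})$. There are $O(1/\eps)$ blocks, of which
$O(r/\eps)$ are within distance $4r$ of a corner. For any other block, the expected number of $W\in\WW$ for which
it is bad is $O(r^c+e^{-cr/\eps})$. This follows from \eqref{good}, since an interval away from the corners can
fail to be clear only if a white path leads from within distance $3r$ of it to distance $\delta/8$. By H\"older's
inequality, \eqref{Ymoment} and \eqref{holes}, the expectation in the statement is
$O(r^{c}+e^{-cr/\eps})+o(1)$ for some smaller $c>0$, as required.
\end{proof}

Next we choose the scale, and the triangles $\Delta^i$, so that the sums $Y_I$ are nearly constant along each side.
This takes the place of a law of large numbers.

\begin{lemma}\label{l_linear}
Given $\eta>0$, $J$ and $k_0$, we can choose $k\ge k_0$ and the triangles $\Delta^i$ so that, for arbitrarily large
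$n$, the following holds with $\PT$-probability at least $1/2$. There are vectors
$\beta_0,\beta_1,\beta_2\in\CC^2$, determined by the tessellation and the channels, such that
\[
 \E\sum_i\sum_{I\subset s_i}|Y_I-r\beta_i|\le\eta .
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ and then $m$ be large constants, and let $w$ be large. In the unscaled tessellation $\TT$, consider a
channel with $w$ in place of $\eps$, around a triangle parallel to $S$ with side $2^{k_0+mJ+2}w$. On each side take
$2^{k_0+mJ}$ consecutive blocks in the middle. Set $y_U=Y_U/w$ if $|Y_U|\le\Lambda w$, and $y_U=0$ otherwise, or if
the channel is not defined.

Choose one of the blocks on a given side uniformly at random. Let $y^{(k)}$ be the average of $y$ over the dyadic run
of $2^k$ blocks containing it. These averages form a reverse martingale bounded by $\Lambda$. So the sum of
$\ET\,\E|y^{(k)}-y^{(k+J)}|^2$ over $k=k_0,k_0+J,\dots,k_0+(m-1)J$ is at most $\Lambda^2$. Hence for some $k$ this
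quantity is at most $3\Lambda^2/m$ on all three sides. On each side there is then a run of $2^{k+J}$ blocks for which
the same bound holds given that the chosen block lies in that run. There are finitely many choices for $k$ and the
three runs, so one choice works for arbitrarily large $w$.

Set $n=2^{k+J}w$ and rescale by $1/n$, so that $w$ becomes $\eps=2^{-k}r$ and each run has length $1$. Let $\Delta^i$
be the translate of the triangle for which the $i$th run stands on $s_i$, and let $\beta_i$ be the average of $y$ over
this run. By stationarity, translating does not affect our bound. So by Markov's inequality, with $\PT$-probability at
least $3/4$,
\[
 \E\sum_i\sum_{I\subset s_i}\Bigl|\sum_{U\ \mathrm{on}\ I}\eps y_U-r\beta_i\Bigr|=O\bigl(\Lambda/\sqrt m\bigr).
\]
With $\PT$-probability $1-o(1)$, \eqref{Ymoment} holds for all these blocks, giving
$\E|Y_U-\eps y_U|=O(\eps\Lambda^{-1/2})$. The total error is thus $O(\Lambda^{-1/2}+\Lambda/\sqrt m)$, which is at
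most $\eta$ for suitable $\Lambda$ and $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thdeg}]
Let $\delta$ be small, and let $\eta$ be much smaller, as specified below. Choose $J$ and $k_0$ large enough for
Lemma~\ref{l_transport}, with $r$ small compared with $\delta$. Then choose $k$ and the $\Delta^i$ by
Lemma~\ref{l_linear}. Each of the finitely many estimates that we use holds with $\PT$-probability tending to $1$. So,
for some arbitrarily large $n$, we may fix a tessellation satisfying all of them and the conclusion of
Lemma~\ref{l_linear}. By Markov's inequality we may also fix the channels, so that
\begin{equation}\label{lin}
 \sum_i\sum_{I\subset s_i}|Y_I-r\beta_i|\le4\eta
\end{equation}
and the bound in Lemma~\ref{l_transport} holds, with $4\eta$ in place of $\eta$, for both choices of $G$.

We first obtain two relations between the $\beta_i$. For $W=\emptyset$ we have $C=G$ and $X(C;S)=0$. The same number of
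intervals, and at least half of them, are clear on each side. Hence
\begin{equation}\label{rel1}
 |\beta_0+\beta_1+\beta_2|=O(\eta).
\end{equation}

Now take $G=G(S_{2\delta})$. By Lemma~\ref{l_orth} we have $\langle X^\ell(S),Z_u\rangle=0$ for every $\ell$, that is,
$\sum_j\tau^j\,\E X(C_j;S)=0$. The colouring of the new faces that defines $C_j$ has probability $1/8$. If $W_j$ meets
$S_{\delta/2}$, then $(W_j,C_j)$ is one of the pairs in Lemma~\ref{l_transport}. If not, then the corresponding expression
is either zero or equal to the term for $W=\emptyset$. Using \eqref{lin}, it follows that
\begin{equation}\label{rel2}
 |F_0\beta_0+F_1\beta_1+F_2\beta_2|=O(\eta),
\end{equation}
where $F_i=r\sum_{I\subset s_i}\sum_j\tau^j\,\Pr(I\subset C_j)$.

An interval away from the corners is clear for $W_j$ with probability $1-O((r/\delta)^c)$. So $F_i$ is close to an average
of $F$ along $s_i$. On $A_i$ we have $\operatorname{Re}(\tau^{-i}F)=-1/2+o(1)$, and $s_i$ is within distance $O(\delta)$ of
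$A_i$. By Lemma~\ref{l_cont}, if $\delta$ and $r/\delta$ are small then $\operatorname{Re}(\tau^{-i}F_i)\le-1/3$ for each $i$.
Since $\sum_i\tau^{-i}=0$, the vector $(F_0,F_1,F_2)$ is at distance at least $1/\sqrt3$ from every multiple of $(1,1,1)$.
Also $|F_i|\le3$. Thus the two linear forms in \eqref{rel1} and \eqref{rel2} are independent, uniformly in all our
parameters. Their common kernel is a line in $\CC^3$.

Regard each $\beta_i$ as a linear functional on $\LL$, in the same way as $X$. For every unit vector $\ell$, the vector
$(\beta_0(\ell),\beta_1(\ell),\beta_2(\ell))$ is within $O(\eta)$ of this line. As $\LL$ has dimension two, we can choose
a unit vector $\ell$ for which it is orthogonal to the line. Then $\beta_i(\ell)=O(\eta)$ for each $i$. We shall show that
$M(\ell)$ is small.

From now on $G=\Gamma$. Call a label {\em long} if it has a tag in $S$ and a tag outside $S_\delta$. Write $\sum'$ for a sum
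over the long labels $(W,C)$ with $W$ white. These all appear in Lemma~\ref{l_transport}, so by \eqref{lin}
\begin{equation}\label{L1}
 \E\,{\sum}'|X^\ell_\la(S)|=O(\eta)\,(1+\E N_\delta).
\end{equation}

We need a corresponding bound on $\Sigma=\sum'|X^\ell_\la(S)|^2$. Cut $S$ into pieces $U$ by a square grid of side $b$, where
$b$ is small compared with $\delta/K$. Expand $|X^\ell_\la(S)|^2$ as a sum over pairs of pieces, and separate the pairs at
distance at most $3Kb$ from the others. By Lemma~\ref{l_local} we have $\Sigma\le\Sigma_1+\Sigma_2$, where
\[
 \Sigma_1=O(1)\sum_U{\sum}'|X_\la(U)|^2,\qquad
 \Sigma_2=N_\delta\sum_{\operatorname{dist}(U,U')>3Kb}\xi_U\xi_{U'} .
\]
By Lemma~\ref{l_arm}, $\E\Sigma_1=O((b/\delta)^c)$. Fix $b$, depending on $\delta$, so that this is at most $\delta$. In each
term of $\Sigma_2$ the three factors are independent. So $\E\Sigma_2^{3/2}$ is bounded in terms of $\delta$ alone. Now
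$\Sigma\le\delta$ unless $\sum'|X^\ell_\la(S)|>\sqrt\delta$. By \eqref{L1}, the probability of this last event tends to $0$ as
$\eta\to0$ with $\delta$ fixed. By H\"older's inequality, we may therefore choose $\eta$, depending only on $\delta$, so that
$\E\Sigma\le3\delta$. The same bound holds for black clusters.

Finally, if $\la$ has a tag in $S$ but is not long, then all its tags are in $S_\delta$, and
$X^\ell_\la(S)=X^\ell_\la-X^\ell_\la(S_\delta\setminus S)$. By the ergodic theorem, \eqref{bessel} and the triangle inequality,
these labels contribute at most
\[
 \Bigl(\sqrt{\mu_\infty(\ell)|S_\delta|}+O(\sqrt\delta)\Bigr)^2+o(1)=\mu_\infty(\ell)|S|+O(\sqrt\delta)+o(1)
\]
to $\E\sum_\la|X^\ell_\la(S)|^2$. By \eqref{bessel}, the whole sum is $\mu(\ell)|S|+o(1)$. These estimates are uniform over unit
vectors $\ell$, as they concern Hermitian forms on $\LL$. Hence $M(\ell)=O(\sqrt\delta)$. Since $M$ is deterministic and $\delta$
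was arbitrary, the minimum of $M$ on the unit sphere is $0$.
\end{proof}

\section{Extensions}

Benjamini and Schramm~\cite{BS} conjectured that the limiting crossing probabilities in Voronoi percolation do not change if the
nuclei are scattered according to any measure comparable with area. Since the conditions of Lemma~\ref{l_crit} are local, we can
deduce this in the Euclidean plane, with no continuity assumption on the density.

\begin{theorem}\label{thdens}
Let $f$ be a measurable function on $\RR^2$, bounded away from $0$ and $\infty$. Let $\TT_n$ be the Voronoi tessellation of a
Poisson process of intensity $n^2f(w)$, or the Johnson--Mehl tessellation with nucleation rate $n^3f(w)$. Then, for every quad $Q$,
we have $\Pr(H(Q))\to\Car(Q)$ in $\PT$-probability as $n\to\infty$.
\end{theorem}

\begin{proof}
Magnify the picture by a factor $n$. Uniformly in $n$ and in the position of a unit square, except with probability
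$O(e^{-cR^2})$ the cells meeting this square have diameter at most $R$ and are determined by the nuclei within distance $R$. So the
sums of $\rho_t^2$ over unit squares have uniformly bounded moments, and their covariances tend to $0$ uniformly with the distance.
By Chebyshev's inequality, (H1) holds in probability.

For a constant density the tessellation is a dilate of the standard one. The forms $\mu$ and $\mu_\infty$ are unchanged by
dilations, and by the proof of Theorem~\ref{thmain} they agree at the map $z\mapsto\ol z$. Let $w$ be a Lebesgue point of $f$. Seen
from $nw$, the magnified process converges in total variation on bounded sets to the homogeneous process of intensity $f(w)$.

Take $\ell$ to be the identity in (H2), and write each term as an integral over $w\in U$ of the contribution of the unit square at
$nw$. By the moment bounds, the mean of the first term tends to $\mu(\ol\ell)|U|$. For the second, restrict to clusters of diameter
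at most $R$, apply Fatou's lemma, and let $R\to\infty$. This shows that the lower limit of its mean is at least
$\mu_\infty(\ol\ell)|U|$. The difference of the two terms is non-negative, so it tends to $0$ in mean.

Hence every subsequence has a further subsequence along which (H1) and (H2) hold almost surely for all squares. The result follows
from Lemma~\ref{l_crit}.
\end{proof}

Our argument gives no rate of convergence, and none should be expected under ergodicity alone; for the Johnson--Mehl model a power
of $n$ is presumably the truth. We have also made essential use of there being three cells at each vertex, which makes the
boundaries between the colours a uniformly random even subgraph. The proof says nothing about critical models without this
structure, such as bond percolation on the Delaunay triangulation.

\end{document}
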